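# The fifth moment of modular L-functions without the Ramanujan conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All newforms have trivial nebentypus, and $\theta=7/64$ is the Kim–Sarnak exponent [KS]. Let $q$ be prime.

**Previous results.** Kıral and Young [KY1] proved $\sum_f L(\frac12,f)^5\ll q^{1+\theta+\varepsilon}$ for the newforms of level $q$ and weight $k\in\{4,6,8,10,14\}$. Blomer and Khan [BK] obtained the same exponent for Maass forms, and Yang [Ya] extended it to number fields.

To my knowledge, the strongest result is that of Blomer, Humphries, Khan and Milinovich [BHKM, Corollary 3]. For Maass forms they obtain $q^{1+\theta/3+\varepsilon}$, and hence $L(\frac12,f)\ll q^{1/5+\theta/15+\varepsilon}$. Their input is the bound $(X^2T^8)^{1+\varepsilon}$ for the sixth moment over all levels $\le X$ and spectral parameters $\le T$.

**New results.** We remove $\theta$ unconditionally, and we allow every even weight.

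**Theorem 1.** *Let $q$ be prime. Let $H_k^*(q)$ be the set of newforms of level $q$ and even weight $k\ge2$, and let $B^*(q)$ be the set of Maass newforms of level $q$. Then*
$$\sum_{f\in H_k^*(q)}L(\tfrac12,f)^5\ll_{k,\varepsilon}q^{1+\varepsilon},\qquad \sum_{f\in B^*(q)}L(\tfrac12,f)^5e^{-t_f^2}\ll_\varepsilon q^{1+\varepsilon}.$$
*In particular $L(\frac12,f)\ll q^{1/5+\varepsilon}$ for fixed weight or bounded $t_f$.*

This is the Lindelöf hypothesis on average. The main ingredient is a sharp eighth moment. For a newform $f$ of level $q_f$, put $\mu_f=(k-1)/2$ in weight $k$ and $\mu_f=it_f$ for Maass forms. Let $C_f=q_f(1+|\mu_f|)^2$.

**Theorem 2.** *For every $\varepsilon>0$ there is $B$ such that, for $Q\ge1$ and $\Re s\ge\frac12$,*
$$\sum_{f\ \mathrm{cuspidal},\ C_f\le Q}|L(s,f)|^8\ll_\varepsilon Q^{2+\varepsilon}(1+|s|)^B.$$

**Method and credit.** For Theorem 2 we exchange the level with its cofactor in the Kloosterman modulus, as in [DI, BHKM]. We also cancel two large Eisenstein terms against each other, an idea from [BHKM]. For the eighth moment the exchange returns a family of the original size. We break this deadlock by first enlarging the level and then iterating, in the spirit of Heath-Brown [HB] and X. Li [Li].

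Section 4 proves a fourth moment reciprocity by the route of Kuznetsov–Motohashi [Mo] and Andersen–Kıral [AK], in a form that admits all weights and both parities. Averaging $\lambda_f(q)$ over the dual family follows [BHKM].

Throughout, $\delta>0$ is small and fixed, and implied constants may depend on $\delta$ and $\varepsilon$. A superscript $(a)$ removes the Euler factors at primes dividing $a$.

## 2. Standard facts

We include among the newforms the Eisenstein series $E_{\chi,t}$, where $\chi$ is primitive of conductor $c_\chi$. They have level $c_\chi^2$, parameter $\mu=it$, and $L$-function $L(s+it,\chi)L(s-it,\bar\chi)$. In weight zero, $\kappa_f=\pm1$ denotes the parity and $\mu_f\in i\mathbb R\cup[-\theta,\theta]$.

The Hecke eigenvalues are real, and we set $\lambda_f=0$ off the integers. By [KS] and [DFI, §19],
$$|\lambda_f(n)|\le\tau(n)n^\theta,\qquad \sum_n\lambda_f(n)^2n^{-1-\delta}\ll C_f^\varepsilon.\tag{1}$$
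For holomorphic forms and Eisenstein series, $\theta$ may be replaced by $0$.

A cusp form with Fricke eigenvalue $\eta_f$ has root number $i^k\eta_f$ or $\kappa_f\eta_f$, and $L(\frac12,f)\ge0$ [Gu]. If $q_f=q$ is prime, then $\lambda_f(q)=-\eta_fq^{-1/2}$.

**Oldforms** ([BM]; for Eisenstein series [Yo, §8]). Let $q_f\mid a$. At level $a$, the space generated by $f$ has an orthogonal basis of vectors of the same norm as $f$, with coefficients
$$\lambda_f^{(d)}(n)=\sum_{r\mid d}\xi_d(r)\,r^{1/2}\lambda_f(n/r),\qquad d\mid a/q_f .$$
The function $\xi$ is jointly multiplicative and independent of $a$. Let $\chi_0$ be the principal character modulo $q_f$, and put $\rho=\lambda_f(p)p^{-1/2}/(1+\chi_0(p)/p)$. Then $(\xi_p(p),\xi_p(1))=(1,-\rho)/\sqrt{1-\rho^2}$, and for $j\ge2$
$$\big(\xi_{p^j}(p^j),\xi_{p^j}(p^{j-1}),\xi_{p^j}(p^{j-2})\big)=\frac{(1,\,-\lambda_f(p)p^{-1/2},\,\chi_0(p)p^{-1})}{\sqrt{(1-\rho^2)(1-\chi_0(p)p^{-2})}}.$$
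All other $\xi_{p^j}(p^i)$ with $j\ge1$ vanish. Hence $\xi_d(r)\ll d^\varepsilon$.

For $E_{1,t}$ we have $1-\rho^2=(1-p^{2\mu-1})(1-p^{-2\mu-1})/(1+1/p)^2$. So $\xi_d(r)$ is holomorphic in $|\Re\mu|<\frac12$, and in closed substrips
$$\xi_d(r)\ll d^\varepsilon(d/r)^{|\Re\mu|-1/2}.\tag{2}$$

If $a=a_0a_1$ with $(a_0,a_1)=1$, the Atkin–Lehner operator $W_{a_1}$ permutes the sequences $r^{1/2}\lambda_f(\cdot/r)$, $r\mid a/q_f$, up to sign. For $E_{1,t}$ the signs are $+1$.

**Trace formulas** ([DI], [Iw, Ch. 9], [KY2, §2], normalized as in [BHKM, §2]). Let $\iota(a)=a\prod_{p\mid a}(1+1/p)$ and
$$\Delta_{a,a_1}(m,n;h)=\frac1{\iota(a)}\int_{q_f\mid a}h(f)\sum_{d\mid a/q_f}(W_{a_1}\lambda_f^{(d)})(m)\,\lambda_f^{(d)}(n)\,df .$$
The harmonic measure $df$ is independent of $a$. It gives a cusp form a mass $\omega_f$ with $C_f^{-\varepsilon}\ll\omega_f\ll C_f^\varepsilon$ [HL, DFI]. On the Eisenstein series its density in $t$ is $O(C_f^\varepsilon)$, and for $\chi=1$ this density is $1/(2\pi|\zeta(1+2it)|^2)$. By the spectral large sieve,
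$$\int_{q_f\mid a,\ |\mu_f|\le T}df\ll(aT^2)^{1+\varepsilon}\qquad(T\ge1).\tag{3}$$

Write $J^+=J$, $J^-=I$ and $\mathcal J_\mu^\pm=\frac{\pi}{\sin\pi\mu}(J^\pm_{-2\mu}-J^\pm_{2\mu})$. Thus $\mathcal J^+_{(k-1)/2}=2\pi i^kJ_{k-1}$ and $\mathcal J^-_\mu=4\cos(\pi\mu)K_{2\mu}$. For an even function $h$ and a pair $H=(H^+,H^-)$, put
$$\mathcal T^\pm h(x)=\int_{\mathbb R}\mathcal J_{it}^\pm(x)h(it)\frac{t\tanh\pi t}{2\pi^2}dt=\frac1{\pi i}\int_{(0)}\frac{J^\pm_{2\nu}(x)}{\cos\pi\nu}\nu h(\nu)\,d\nu,\tag{4}$$
$$\widehat H(f)=\int_0^\infty\big(H^+(x)\mathcal J^+_{\mu_f}(x)+\kappa_fH^-(x)\mathcal J^-_{\mu_f}(x)\big)\frac{dx}x .$$
The $H^-$ term is zero for holomorphic $f$.

**(K1)** Let $h$ be even, holomorphic and $O((1+|\mu|)^{-5/2})$ in $|\Re\mu|\le1$. Put $h(f)=h(\mu_f)$ in weight zero and $h(f)=h_k$ in weight $k$, where $h_k$ decays rapidly. With $\phi=\mathcal T^+h+\sum_k\frac{k-1}\pi i^kh_kJ_{k-1}$,
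$$\Delta_{a,1}(m,n;h)=\frac{\mathbf 1_{m=n}}{2\pi^2}\Big(\int_{\mathbb R} h(it)\,t\tanh(\pi t)\,dt+\sum_k(k-1)h_k\Big)+\sum_{a\mid c}\frac{S(m,n;c)}c\phi\Big(\frac{4\pi\sqrt{mn}}c\Big).$$

**(K2)** If $x^j(H^\pm)^{(j)}(x)\ll\min(x^3,x^{-5/2})$ for $j\le3$, then
$$\sum_\pm\sum_{a_0\mid c,\ (c,a_1)=1}\frac{S(m\bar a_1,\pm n;c)}{c\sqrt{a_1}}H^\pm\Big(\frac{4\pi\sqrt{mn}}{c\sqrt{a_1}}\Big)=\Delta_{a,a_1}(m,n;\widehat H).$$
For $H=(J_{k-1},0)$, the transform $\widehat H$ equals $\pi i^k/(k-1)$ in weight $k$ and vanishes elsewhere. Petersson's formula says that (K2) then holds with $-\frac{i^k}{2\pi}\mathbf 1_{m=n}\mathbf 1_{a_1=1}$ added on the right.

## 3. The eighth moment

For $1\le\alpha\le3$, let $\mathbf P(\alpha)$ be the statement of Theorem 2 with $Q^{1+\alpha+\varepsilon}$ in place of $Q^{2+\varepsilon}$. Convexity and (3) give $\mathbf P(3)$. It suffices to check $\mathbf P(\alpha)$ on $\Re s=\frac12$, by Phragmén–Lindelöf applied to $\sum c_fL(s,f)^8$ with $|c_f|=1$.

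The approximate functional equation and the hybrid large sieve [IK, Ch. 7], for polynomials of length $(RT)^{4+\varepsilon}$, give
$$\sum_{c_\chi\le R}\int_{-T}^T|L(\sigma+it,\chi)|^{16}dt\ll(RT)^{4+\varepsilon}\qquad(R,T\ge1,\ \tfrac12\le\sigma\le\tfrac34).$$
Hence $\mathbf P(\alpha)$ implies, with the Eisenstein series included,
$$\int_{C_f\le Q}|L(s,f)|^8df\ll Q^{1+\alpha+\varepsilon}(1+|s|)^B\qquad(\tfrac12\le\Re s\le\tfrac34).\tag{5}$$

### 3.1. A positive test function

Let $T\ge1$, $h(\mu)=T^{-2}e^{-(\mu/T)^4}$ and $h_k=h(\frac{k-1}2)$. This weight is positive on the whole spectrum. Let $\phi$ be as in (K1).

**Lemma 3.** *For $\Re z=6$, the pair $(x^{-z}\phi(x),0)$ satisfies the hypothesis of (K2). Its transform $h_z(\mu_f)$ continues holomorphically to $-1<\Re z\le6$, and $h_0=h$. For $-1+\delta\le\Re z\le6$, uniformly in $T$ and $f$,*
$$h_z(\mu_f)\ll e^{|z|^2/2}(1+|\mu_f|)^{-2-2\Re z}.$$

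*Proof.* Let $\mathcal C$ be the part in $\Re\nu>0$ of the positively oriented boundary of the cross $\{|\Re\nu|<10T\}\cup\{|\Im\nu|<10T\}$. On $\mathcal C$ we have $h(\nu)\ll T^{-2}e^{-|\nu/T|^4/2}$. Move the contour in (4) to $\mathcal C$. The residues at the half-integers cancel the holomorphic terms of $\phi$, so
$$\phi(x)=\frac1{\pi i}\int_{\mathcal C}\frac{J_{2\nu}(x)}{\cos\pi\nu}\nu h(\nu)\,d\nu .$$
The integrals of Poisson and Schläfli, with $2J_a'=J_{a-1}-J_{a+1}$, give $J_{2\nu}^{(j)}(x)\ll e^{2\pi|\nu|}\min(1,x^{17})$ on $\mathcal C$ for $j\le3$. This proves the first claim.

Put $g(u)=\Gamma(u-\frac z2)/\Gamma(1+u+\frac z2)$. The Weber–Schafheitlin integral [GR, 6.574.2] and the reflection formula give
$$h_z(\mu)=\frac{\Gamma(1+z)}{2^z\pi i}\int_{\mathcal C}\frac{\cos\pi(\nu-\frac z2)}{\cos\pi\nu}\,g(\nu+\mu)g(\nu-\mu)\,\nu h(\nu)\,d\nu .\tag{6}$$

Let $E$ denote quantities of size $\exp O((1+|z|)\log(2+|z|))$. Integrating $\Gamma'/\Gamma$ from $u-\frac z2$ to $1+u+\frac z2$ shows that $g(u)\ll E|u|^{-1-\Re z}$ for $\Re u\ge5$. In weight zero this applies to both $u=\nu\pm\mu$.

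If $\mu$ is a positive half-integer and $u=\nu-\mu$, then
$$\cos\pi(\nu-\tfrac z2)\,g(u)=\frac{\pm\pi}{\Gamma(1+\frac z2+u)\Gamma(1+\frac z2-u)}\ll Ee^{\pi|\Im u|}|u|^{-1-\Re z}.$$
This follows from the preceding bound and symmetry if $|\Re u|\ge5$, and from Stirling's formula otherwise. In all cases (6) provides the continuation, and
$$h_z(\mu)\ll E\int_{\mathcal C}|\nu^2-\mu^2|^{-1-\Re z}|\nu h(\nu)\,d\nu| .$$
Since $\mu^2$ is real and $|\Im\nu^2|\ge T^2$, we have $|\nu^2-\mu^2|\gg(T+|\mu|)^2|\nu/T|^{-2}$. The stated bound follows.

Finally, $h_0(\mu)=\frac1{2\pi i}\oint\frac{\nu h(\nu)}{\nu^2-\mu^2}d\nu=h(\mu)$, where the integral is over the whole boundary of the cross. ∎

### 3.2. Dirichlet polynomials

Let $\beta$ be multiplicative and supported on squarefree integers, with $\beta(p)=4$ for $p>10^4$ and $\beta(p)=0$ otherwise. Put $D_{f,d}(s)=\sum_n\beta(n)\lambda_f^{(d)}(n)n^{-s}$ and $D_f=D_{f,1}$.

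For $\Re s\ge\frac12$ we have $|\beta(p)\lambda_f(p)p^{-s}|\le\frac12$. Write $L(s,f)^4=G_f(s)D_f(s)$. The Euler factors of $G_f^{\pm1}$ are $1+O((1+\lambda_f(p)^2)p^{-2\Re s})$. By (1), $G_f^{\pm1}$ is therefore holomorphic and $O(C_f^\varepsilon)$ in $\Re s\ge\frac12+\delta$. In that region
$$D_{f,d}(s)=D_f(s)\sum_{r\mid d}\xi_d(r)\beta(r)r^{1/2-s}\prod_{p\mid r}\Big(1+\frac{\beta(p)\lambda_f(p)}{p^s}\Big)^{-1}\ll(dC_f)^\varepsilon|L(s,f)|^4.\tag{7}$$

Fix a real smooth $V$ supported in $[\frac12,2]$ with $\sum_{j\ge0}V(x/2^j)=1$ for $x\ge1$. Let $\widetilde V$ be its Mellin transform. For $N\ge1$ put
$$A_{f,d}(w)=\sum_n\frac{\beta(n)\lambda_f^{(d)}(n)}{n^w}V\Big(\frac nN\Big)=\frac1{2\pi i}\int_{(2)}D_{f,d}(s)\widetilde V(s-w)N^{s-w}ds .$$

**Proposition 4.** *Assume $\mathbf P(\alpha)$. For $M\ge Q\ge1$, $N\ge1$ and $\frac12\le\Re w\le1$,*
$$\sum_{f\ \mathrm{cuspidal},\ C_f\le Q}\frac{|A_{f,1}(w)|^2}{C_f}\ll(MN)^\varepsilon(1+|w|)^{O_{\alpha,\varepsilon}(1)}\big(M+(N/M)^\alpha\big).$$

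*Proof.* We suppress factors polynomial in $w$ and $z$. Those in $z$, and the factor $e^{|z|^2/2}$ of Lemma 3, are absorbed by $e^{z^2}$ below.

**Exchanging the level.** Let
$$U(x)=\frac1{2\pi i}\int_{(6)}e^{z^2}x^{\pm z}dz=\frac{e^{-(\log x)^2/4}}{2\sqrt\pi}.$$
Sum (K1) over $a$ with weight $U(a/M)$, and write the modulus as $ac$. If $x=4\pi\sqrt{mn}/(ac)$, then $(a/M)^z=(4\pi\sqrt{mn}/(cM))^zx^{-z}$. So for fixed $c$ and $z$, the sum over $a$ is the left side of (K2) at level $c$, with test function $(x^{-z}\phi,0)$.

Multiply by $\beta(m)\beta(n)m^{-w}n^{-\bar w}V(m/N)V(n/N)$ and sum over $m,n$. Put
$$\mathcal Z(z;\mathfrak h;w_1,w_2)=\sum_{c\ge1}\frac{c^{-z}}{\iota(c)}\int_{q_f\mid c}\mathfrak h(\mu_f)\sum_{d\mid c/q_f}A_{f,d}(w_1)A_{f,d}(w_2)\,df .$$
Everything converges absolutely, and we obtain
$$\int_{(6)}e^{z^2}M^z\mathcal Z(z;h;w,\bar w)\frac{dz}{2\pi i}=\int_{(6)}e^{z^2}\Big(\frac{4\pi}M\Big)^z\mathcal Z\big(z;h_z;w-\tfrac z2,\bar w-\tfrac z2\big)\frac{dz}{2\pi i}+O(MN^\varepsilon).\tag{8}$$
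The error term is the diagonal.

Write $A_{f,d}=R_{f,d}+P_{f,d}$, where $R$ is the integral on $\Re s=\frac12+\delta$ and $P$ is the sum of the residues. Both are entire in $w$. By (7),
$$R_{f,d}(w)\ll N^{1/2+\delta-\Re w}(dC_f)^\varepsilon\mathcal L_f^{1/2},\qquad \mathcal L_f=\int_{\mathbb R}\frac{|L(\frac12+\delta+iu,f)|^8}{(1+|u|)^{B+2}}du .$$
The term $P$ vanishes unless $f=E_{1,t}$. In that case, integrate over the boundary of the union of the discs of radius $\delta$ about $1\pm it$. By (2), the identity in (7) and the decay of $\widetilde V$,
$$P_{f,d}(w)\ll N^{1+\delta-\Re w}d^{-1/2+3\delta/2}(1+|t|)^{-100}.$$
Split both sides of (8) into the parts $RR$, $PR+RP$ and $PP$.

**The part $RR$ on the right.** Move to $\Re z=\alpha+\delta$. By Lemma 3 and (5), this part is
$$\ll N^{2\delta}(N/M)^{\alpha+\delta}\int C_f^{-1-\alpha-\delta+\varepsilon}\mathcal L_f\,df\ll N^{3\delta}(N/M)^\alpha .$$

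**The mixed parts.** On both sides move to $\Re z=\delta$, where the $c$-sum still converges. These parts are $O((MN)^{3\delta}N^{1/2})$.

**The parts $PP$.** Here $q_f=1$, and $P_{f,d}$ does not depend on $c$. We have
$$\sum_{c\equiv0\ (d)}\frac{c^{-z}}{\iota(c)}=\zeta(1+z)\frac{d^{-z}}{\iota(d)}\prod_{p\nmid d}\Big(1-\frac{p^{-1-z}}{p+1}\Big).$$
This product and the remaining sum over $d$ converge absolutely for $\Re z\ge-1+4\delta$. Move both integrals to that line. Each crosses only a simple pole at $z=0$. Since $h_0=h$, the two residues are equal, and they cancel. The remaining integrals are $O(N^{1+2\delta}M^{-1+4\delta})$ on the left and $O(N^{6\delta}M)$ on the right.

**Positivity.** Note that $N^{1/2}+N/M\ll M+(N/M)^\alpha$. The part $RR$ on the left therefore satisfies
$$\sum_c\frac{U(c/M)}{\iota(c)}\int_{q_f\mid c}h(\mu_f)\sum_{d\mid c/q_f}|R_{f,d}(w)|^2df\ll(MN)^{6\delta}\big(M+(N/M)^\alpha\big).$$
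Keep only $d=1$ and the cusp forms with $C_f\le Q$ and $T\le1+|\mu_f|<2T$. For these, $R=A$ and $h(\mu_f)\gg(1+|\mu_f|)^{-2}$. Since $q_f\le M$, also $\sum_{q_f\mid c}U(c/M)/\iota(c)\gg M^{-\varepsilon}/q_f$. Summing over dyadic $T$ completes the proof. ∎

### 3.3. Proof of Theorem 2

Let $\Re s=\frac12$, let $f$ be cuspidal with $C_f\le Q$, and put $Y=Q^2(1+|s|)^4$. Write $\gamma_f$ for the gamma factor of $f$. The functional equation gives
$$|L(s,f)|^4\le\Big|\frac1{\pi i}\int_{(2)}G_f(s+u)D_f(s+u)\,q_f^{2u}\frac{\gamma_f(s+u)^4}{\gamma_f(s)^4}e^{u^2}\frac{du}u\Big| .$$
By Stirling's formula, $q_f^{2u}\gamma_f(s+u)^4/\gamma_f(s)^4\ll Y^{\Re u}e^{O(|u|)}$ for fixed $\Re u>0$.

Decompose $D_f$ into the polynomials $A_{f,1}$ with $N=2^j$. Move the contour far to the right if $N>Y^{1+\delta}$, and to $\Re u=\delta$ otherwise. This gives
$$|L(s,f)|^8\ll1+Y^{3\delta}\sum_{N=2^j\le Y^{1+\delta}}\int_{\mathbb R}|A_{f,1}(s+\delta+iy)|^2e^{-y^2/2}dy .$$
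Apply Proposition 4 with $M=Q^{2\alpha/(1+\alpha)}\ge Q$. We conclude that $\mathbf P(\alpha)$ implies $\mathbf P(2\alpha/(1+\alpha))$. Starting from $\alpha=3$, the iterates tend to $1$. ∎

## 4. The twisted fourth moment

Let $\mathcal N=\{\frac{21}2,\frac{23}2,\dots,\frac{121}2\}$. Fix a smooth $\psi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Call $H$ *admissible of norm at most $\mathfrak n$* if
$$H^+=H_0^++c_0\tfrac x2\psi+\sum_{\nu\in\mathcal N}c_\nu J_{2\nu},\qquad H^-=H_0^-+c_0\tfrac x2\psi,$$
where $|c_0|,|c_\nu|\le\mathfrak n$ and $|x^j(H_0^\pm)^{(j)}(x)|\le\mathfrak n\min(x^3,x^{-10})$ for $j\le30$.

With $\tau^{-1}$ the Dirichlet inverse of $\tau$, put
$$\Lambda_f(\ell;s)=\sum_{d\mid\ell}\tau^{-1}(d)d^{-s}\lambda_f(\ell/d).$$

**Proposition 5.** *Let $q$ be prime and $1\le X<q$. If each $H_\ell$ is admissible of norm at most $1$, then*
$$\sum_{\ell\le X}\frac1{\sqrt\ell}\sum_{q_f=q}\omega_f\eta_fL(\tfrac12,f)^4\Lambda_f(\ell;\tfrac12)\widehat{H_\ell}(f)\ll q^{1+\varepsilon}\Big(1+\frac X{\sqrt q}\Big).$$

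The proof occupies the rest of this section. Put
$$\Omega=\{\tfrac25<\Re s<\tfrac{21}{10},\ |\Im s|<\tfrac1{10}\},\qquad I_\delta=\{\Re s=\tfrac12+\delta,\ |\Im s|\le\tfrac1{20}\}.$$

### 4.1. Families of test functions

We use the Mellin pair
$$H(x)=\frac1{2\pi i}\int\Phi(v)(x/2)^{2v}dv,\qquad \Phi(v)=2\int_0^\infty H(x)(x/2)^{-2v}\frac{dx}x .$$
The function $J_{2\nu}$ corresponds to $\mathfrak j_\nu(v)=\Gamma(\nu-v)/\Gamma(\nu+1+v)$.

A *family* is a collection of pairs $H_s$, $s\in\Omega$, whose transforms have the form
$$\Phi_s^+=\Psi_s^++\sum_{\nu\in\mathcal N}c_\nu(s)\mathfrak j_\nu,\qquad \Phi_s^-=\Psi_s^- .$$
Here the $c_\nu$ are holomorphic in $\Omega$. The $\Psi_s^\pm(v)$ are holomorphic in $(s,v)$ for $-\frac32<\Re v<\Re s$, and are $O((1+|v|)^{-10})$ locally uniformly in $(s,\Re v)$.

The $\Psi$-part contributes
$$\frac1{2\pi i}\int_{(1/5)}\Gamma(v+\mu_f)\Gamma(v-\mu_f)\big(\Psi_s^+(v)\cos\pi v+\kappa_f\Psi_s^-(v)\cos\pi\mu_f\big)dv\tag{9}$$
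to $\widehat H_s(f)$. For $|\mu_f|\ge2$, move to $\Re v=-\frac54$. Any residues, at $v=\pm\mu_f$ and $\pm\mu_f-1$, are $O(|\mu_f|^{-10})$. On the new line, the two kernels are $O(|\mu_f|^{-7/2}(1+|v|)^{7/2})$ by Stirling's formula. Thus, locally uniformly in $s$,
$$\widehat H_s(f)\ll(1+|\mu_f|)^{-7/2}.\tag{10}$$
If $\Re s>\frac12$, moving instead to $\Re v=\frac12$ continues (9) holomorphically in $\mu$ to $|\Re\mu|<\frac12$.

Given an admissible $H$ of norm at most $1$, define $H_s$ by replacing $H_0^\pm$ with $(x/2)^{4s-2}H_0^\pm$ and $\frac x2\psi$ with $(x/2)^{2s}\psi$. Then $H_{1/2}=H$ and
$$\Psi_s^\pm(v)=\Phi_0^\pm(v-2s+1)+c_0\,\Xi(s-v).$$
Here $\Phi_0^\pm$, the transform of $H_0^\pm$, is holomorphic in $-5<\Re v<\frac32$ and is $O((1+|v|)^{-30})$ in closed substrips. The function $\Xi$ decays rapidly in vertical strips, and its only pole is a simple one at $0$. So $H_s$ is a family. Define $H_s^*$ by
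$$\Phi_s^{*\pm}(v)=\frac{\Gamma(s-v)^4}{\pi^2}\Big[\big(1+\cos^2\pi(s-v)\big)\Phi_s^\pm(2s-1-v)+2\cos\pi(s-v)\,\Phi_s^\mp(2s-1-v)\Big].$$

**Lemma 6.** *$H_s^*$ is a family, with bounds uniform in $H$.*

*Proof.* The gamma and cosine factors together are $O((1+|v|)^{13})$. This handles the terms $\Phi_0^\pm(-v)$. The term $\Xi(1-s+v)$ is multiplied by $(1+\cos\pi(s-v))^2$, which cancels its pole.

The contributions of $\mathfrak j_\nu$ are holomorphic in the required region, and the one to $\Phi^{*-}_s$ decays exponentially. Let $\nu_0=\frac{21}2$. By the reflection formula, the contribution to $\Phi_s^{*+}$ is $\pm\mathfrak j_{\nu_0}(v)$ times
$$\frac{\Gamma(s-v)^4}{\prod_\pm\Gamma(2s\pm\nu-v)\Gamma(\pm\nu_0-v)}\cdot\frac{3+\cos2\pi(s-v)}{\cos2\pi s+\cos2\pi(s-v)} .$$
As $|\Im v|\to\infty$, the second factor is $1+O(e^{-2\pi|\Im v|})$. By Stirling's series in $|\arg(-v)|\le\frac{3\pi}4$, the first factor is $\sum_{j=0}^{50}m_j(s)v^{-j}+O(|v|^{-51})$, with polynomials $m_j$.

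For $0\le j\le50$ we have $\mathfrak j_{\nu_0+j}/\mathfrak j_{\nu_0}=(\nu_0-v)_j/(\nu_0+1+v)_j$ in Pochhammer notation. These form a basis of the space of functions $p(v)/(\nu_0+1+v)_{50}$ with $\deg p\le50$. A linear combination of them therefore has any prescribed first 51 Laurent coefficients at infinity. Subtracting the corresponding combination of the $\mathfrak j_{\nu_0+j}$ leaves $O(|v|^{-10})$. ∎

### 4.2. A symmetric Dirichlet series

For $x=d/c\in\mathbb Q/\mathbb Z$ in lowest terms, put $x^\vee=\bar d/c$. The Estermann function $\mathcal E(w,x)=\sum_n\tau(n)e(nx)n^{-w}$ is holomorphic apart from a double pole at $w=1$, whose polar part depends only on $c$. It satisfies the classical functional equation
$$\mathcal E(w,x)=\mathfrak g(w)c^{1-2w}\big[\mathcal E(1-w,x^\vee)-\cos(\pi w)\,\mathcal E(1-w,-x^\vee)\big],\qquad \mathfrak g(w)=2(2\pi)^{2w-2}\Gamma(1-w)^2 .$$
In particular $\mathcal E(0,x)+\mathcal E(0,-x)=\frac12$.

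For coprime $a,b$ and $|s-2|<\frac1{20}$, define
$$\mathcal X_{a,b}^\pm(s,w)=\sum_{c\ge1}c^{2w-1-2s}(a,c)^{1-2w}\sum_{\substack{d\bmod c\\(d,c)=1}}\mathcal E\big(w,(ad/c)^\vee\big)\,\mathcal E(w,\pm bd/c).$$
For $-\frac13\le\Re w\le\frac43$, away from $w=1$, Phragmén–Lindelöf gives $c^w\mathcal E(w,x)\ll c^{4/3}(1+|w|)^{O(1)}$. So the series converges there. Applying the functional equation twice, and $d\mapsto-d$, gives
$$\mathcal X^\pm_{a,b}(s,w)=\mathfrak g(w)^2\big[(1+\cos^2\pi w)\mathcal X^\pm_{b,a}(s,1-w)-2\cos(\pi w)\mathcal X^\mp_{b,a}(s,1-w)\big].\tag{11}$$
For any family put
$$\mathcal M_{a,b}(s;H)=\frac1{\sqrt a}\sum_\pm\frac1{2\pi i}\int_{(3/4)}\Phi_s^\pm(v)\Big(\frac{4\pi^2b}a\Big)^v\mathcal X^\pm_{a,b}(s,s-v)\,dv .$$

**Lemma 7.** *Let $H$ be admissible of norm at most $1$, and let $\ell<q$. Then*
$$\mathcal M_{q,\ell}(s;H)=(\ell/q)^{2s-1/2}\mathcal M_{\ell,q}(s;H^*)+\mathcal P(s),$$
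*where $\mathcal P$ continues holomorphically to $\Omega\cap\{\Re s>\frac12\}$ and is $O(q^{O(\delta)}\ell^{-1/2})$ on $I_\delta$.*

*Proof.* Move the contour to $\Re v=2\Re s-\frac74$, apply (11), and substitute $v\mapsto2s-1-v$. This gives the first term on the right. By Lemma 6 the integrand is $O(|v|^{-5/2})$ on both lines, so Phragmén–Lindelöf justifies the shift. With $w=s-v$, the poles crossed are $w=0$ and $w=1$.

The pole at $w=0$ comes from $\Xi$. It contributes a constant multiple of
$$c_0\,q^{-1/2}(4\pi^2\ell/q)^s\sum_c\varphi(c)(q,c)c^{-1-2s}.$$
This converges for $\Re s>\frac12$ and is $O(\ell^{1/2}/q)$ on $I_\delta$.

For the pole at $w=1$, let $\mathcal E_c(w)$ be the mean of $\mathcal E(w,d/c)$ over reduced residues $d$. Expanding the Ramanujan sum, with $\operatorname{Mob}$ the Möbius function, gives
$$\mathcal E_c(w)=\frac{\zeta(w)^2}{\varphi(c)}\sum_{r\mid c}\operatorname{Mob}(c/r)\,r^{1-w}\prod_{p^j\|r}(j+1-jp^{-w}).$$
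Each difference $\mathcal E(w,d/c)-\mathcal E_c(w)$ is entire and has mean zero over $d$. Hence $\mathcal X^\pm_{q,\ell}$ has the same polar part as
$$\sum_cc^{2w-1-2s}(q,c)^{1-2w}\varphi(c)\,\mathcal E_{c/(q,c)}(w)\,\mathcal E_{c/(\ell,c)}(w).$$
For $|w-1|=\delta/4$ and $\Re s\ge\frac12+\delta$, the terms are $O((\ell,c)c^{-1-\delta+\varepsilon})$. This gives the continuation. On $I_\delta$, Cauchy's formula bounds the residue by $q^{O(\delta)}q^{-1/2}(\ell/q)^{-1/2}$. ∎

### 4.3. The spectral expansion

**Lemma 8.** *For any family, $\mathcal M_{a,b}(s;H)$ continues through the upper half of $\Omega$ to $\Omega\cap\{\frac12<\Re s<1\}$. On $I_\delta$ it equals*
$$\frac1{\iota(a)}\int_{q_f\mid a}\widehat H_s(f)Z_f(s)\,df+O\big((ab)^\varepsilon b^{1/2}a^{-1}\big),$$
*where $Z_f(s)\ll a^\varepsilon|L(s,f)^4\Lambda_f(b;s)|$. If $a=q_f=q$ is prime, then*
$$Z_f(s)=\frac{\eta_fL(s,f)^4\Lambda_f(b;s)}{\zeta(2s)\zeta^{(qb)}(2s)} .$$

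*Proof.* **Kloosterman sums.** Given $c$, write $a=a_0a_1$, where $a_0$ is the product of those $p^j\|a$ that divide $c$. Then $c=gc'$, where $a_0\mid c'$, $(c',a_1)=1$ and $g\mid a_1/\operatorname{rad}(a_1)$. Moreover $(a,c)=a_0g$ and $(ad/c)^\vee=a_0g\,\overline{a_1d}/c'$.

Expand both Estermann series. By the Chinese remainder theorem, the sum over $d$ is $S(0,n;g)S(a_0m\bar a_1,\pm bn;c')$. Therefore
$$\mathcal M_{a,b}=\sum_{a_0,g}\frac{a_0^{1/2-2s}}{g^{2s}}\sum_{m,n}\frac{\tau(m)\tau(n)S(0,n;g)}{(mn)^s}\sum_{\pm,\,c'}\frac{S(a_0m\bar a_1,\pm bn;c')}{c'\sqrt{a_1}}H_s^\pm\Big(\frac{4\pi\sqrt{a_0mbn}}{c'\sqrt{a_1}}\Big).$$
For $s$ near $2$, the $\Psi$-part satisfies the hypothesis of (K2), and Petersson's formula applies to the rest. We obtain the stated spectral integral, with
$$Z_f(s)=\sum_{a_0,g}\frac{a_0^{1/2-2s}}{g^{2s}}\sum_{d\mid a/q_f}\sum_{m,n}\frac{\tau(m)\tau(n)S(0,n;g)}{(mn)^s}(W_{a_1}\lambda_f^{(d)})(a_0m)\,\lambda_f^{(d)}(bn).$$
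There is also a diagonal term: a linear combination of the $c_\nu(s)$ times $a^{1/2-2s}\sum_{am=bn}\tau(m)\tau(n)(mn)^{-s}$. It converges for $\Re s>\frac12$ and is $O((ab)^\varepsilon a^{-1}b^{-1/2})$ on $I_\delta$.

**Local factors.** The Hecke relations give
$$Z_f(s)=\frac{L^{(a)}(s,f)^4\Lambda_f(b;s)}{\zeta^{(a)}(2s)\zeta^{(ab)}(2s)}\,Y_f(s),$$
where $Y_f$ is the series for $Z_f$ with $b=1$ and $m,n\mid a^\infty$.

Let $\sigma=\Re s\ge\frac12+\delta$. For $u=\lambda_f^{(d)}$ or $u=W_{a_1}\lambda_f^{(d)}$, the formulas of §2 give
$$\sum_{n\mid a^\infty}\tau(n)|u(n)|n^{-\sigma}\ll a^\varepsilon .$$
The $m$-sum is therefore $O(a_0^\sigma a^\varepsilon)$. Since $|S(0,n;g)|\le g$, we get $Y_f\ll a^\varepsilon$. By (2), this remains true for $E_{1,t}$ continued to $|\Re\mu|\le\frac12-\frac\delta2$.

If $a=q_f=q$, the terms $a_0=1$ and $a_0=q$ give
$$Y_f=\big(\eta_f+q^{1/2-2s}\lambda_f(q)\big)L_q(s,f)^4=\eta_f(1-q^{-2s})L_q(s,f)^4,$$
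where $L_q$ is the Euler factor at $q$. This is the stated formula.

**Continuation.** By Theorem 2, (3) and Cauchy–Schwarz, the cuspidal fourth moment over $q_f\mid a$, $|\mu_f|\le T$ is $O_a(T^{3+\varepsilon})$. By (10), the cuspidal part is therefore holomorphic for $\Re s>\frac12$. So is the Eisenstein part with $\chi\ne1$, by convexity.

For $\chi=1$, the integrand in $\mu=it$ is
$$\frac{\zeta(s+\mu)^4\zeta(s-\mu)^4}{\zeta(1+2\mu)\zeta(1-2\mu)}$$
times a function holomorphic in $|\Re\mu|<\frac12$. The denominator has no zeros in this strip with $|\Im\mu|<1$. When $s$ crosses $\Re s=1$, the continuation acquires the residues at $\mu=\pm(1-s)$.

For $s\in I_\delta$, evaluate these residues on circles of radius $\delta/2$. There $\Lambda_f(b;s)\ll b^{1/2+\varepsilon}$ and $Y_f\ll a^\varepsilon$. The residues thus contribute $O((ab)^\varepsilon b^{1/2}/a)$. ∎

### 4.4. Proof of Proposition 5

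Let $H_{\ell,s}$ be the family attached to $H_\ell$, and put
$$F(s)=\frac1{q+1}\sum_{\ell\le X}\frac1{\sqrt\ell}\sum_{q_f=q}\omega_f\eta_fL(s,f)^4\Lambda_f(\ell;s)\widehat H_{\ell,s}(f).$$
Apply Lemma 8 to both sides of Lemma 7. On the level $q$ side, the forms of level one contribute $O(q^{\varepsilon-1}\ell^{1/2})$, and there are no Eisenstein newforms of level $q$. Summing over $\ell$, we find for $s\in I_\delta$ that
$$F(s)\ll q^{O(\delta)}\Big(1+\frac1{\sqrt q}\int_{q_f\le X}\frac{|L(s,f)|^4(1+|\lambda_f(q)|)}{q_f(1+|\mu_f|)^{7/2}}df\Big).\tag{12}$$
We claim that
$$\int_{q_f\le X}\frac{|L(s,f)|^8\,df}{q_f(1+|\mu_f|)^{9/2}}\ll X^{1+\varepsilon},\qquad \int_{q_f\le X}\frac{(1+\lambda_f(q)^2)\,df}{q_f(1+|\mu_f|)^{5/2}}\ll q^\varepsilon(X+\sqrt q).$$
The first bound follows from (5) with $\alpha=1$ by dyadic summation.

In the second, (3) and Deligne's bound handle the constant term and the holomorphic forms. For weight zero use (K1) with $h(\mu)=(4-\mu^2)^{-5/4}$ and $h_k=0$. Moving the contour in (4) to $\Re\nu=\frac14+\frac\varepsilon2$ gives $\phi(x)\ll x^{1/2+\varepsilon}$. Weil's bound then yields
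$$\Delta_{a,1}(q,q;h)\ll1+q^{1/2+\varepsilon}/a\qquad(a<q).$$
By positivity keep only $q_f=a$, and sum over $a\le X$. This proves the claim.

Cauchy–Schwarz in (12) now gives $F(s)\ll q^{O(\delta)}(1+X/\sqrt q)$ on $I_\delta$.

It remains to pass to $s=\frac12$. Put $z=s-\frac12-\delta$, and consider the rectangle $-\frac1{20}\le\Re z\le0$, $|\Im z|\le\frac1{20}$. Where $\Re s<\frac12$, the functional equation gives $L(s,f)\ll C_f^{1/20}|L(1-s,f)|$. The terms of $F$ with $|\mu_f|\asymp T$ therefore contribute $O(q^{O(1)}T^{3+2/5-7/2+\varepsilon})$. So $F$ is holomorphic and $O(q^C)$ on the rectangle, with $C$ absolute.

On the right side of the rectangle, which is $I_\delta$, we have $\Re(z+z^2)\le0$. On the other three sides, $\Re(z+z^2)\le-\frac1{400}$. The maximum principle for $F(s)q^{400C(z+z^2)}$ gives
$$F(\tfrac12)\ll q^{O(\delta)}(1+X/\sqrt q).$$
As $\delta$ is arbitrary, Proposition 5 follows. ∎

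## 5. Proof of Theorem 1

**Lemma 9.** (i) *For even $k\ge4$, the pair $(J_{k-1},0)$ is admissible.*

(ii) *Let $\kappa=\pm1$. Let $h$ be even and entire, with $|h(\mu)|\le\mathfrak n e^{-|\mu|^2/4}$ for $|\Re\mu|\le2$. Suppose $h(\frac32)=0$, and also $h(\frac12)=0$ if $\kappa=1$. Then there is an admissible $H$ of norm $O(\mathfrak n)$ with $\widehat H(f)=h(\mu_f)$ for Maass forms of parity $\kappa$ and for forms of weight $2$, and $\widehat H(f)=0$ for all other cusp forms.*

*Proof.* For $x\ge1$, and $\mu$ imaginary or fixed, Hankel's expansion [Wa, §7.2] gives
$$\mathcal J^+_\mu(x)=\sum_{j=0}^{50}a_j(\mu^2)x^{-1/2-j}\sin\big(x-\tfrac\pi4+\tfrac{j\pi}2\big)+O(e^{O(|\mu|)}x^{-51}).$$
Here $a_j$ is a polynomial of degree $j$, and the derivatives of the error satisfy the same bound. Let $p_\nu$ be the Lagrange polynomials for the nodes $\nu^2$, $\nu\in\mathcal N$. Then $\mathcal J_\mu^+-\sum_\nu p_\nu(\mu^2)\mathcal J_\nu^+$ and its derivatives are $O(e^{O(|\mu|)}x^{-51})$. Since $J_{k-1}$ vanishes to order at least $3$ at $0$, (i) follows.

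For (ii), take
$$H^+=\tfrac12\mathcal T^+h-\pi^{-1}h(\tfrac12)J_1,\qquad H^-=\tfrac\kappa2\mathcal T^-h .$$
We use the Sears–Titchmarsh and Kontorovich–Lebedev inversion formulas [Iw, Appendix B]. They show that $(\mathcal T^+h,0)$ and $(0,\mathcal T^-h)$ have transforms $h(\mu_f)$ and $\kappa_fh(\mu_f)$ in weight zero, and zero on holomorphic forms. So $\widehat H$ is as stated.

At infinity, $H^-$ decays exponentially, and $H^+$ is handled by the interpolation above. Near $0$, move the contour in (4) to $\Re\nu=2$. This gives
$$\mathcal T^\pm h=\pi^{-1}h(\tfrac12)J_1^\pm+O(\mathfrak nx^4),$$
with the corresponding bounds for derivatives. Hence both $H^+$ and $H^-$ equal $-\frac{h(1/2)}{2\pi}\cdot\frac x2+O(\mathfrak nx^3)$, as admissibility requires. ∎

Let $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. The gamma factor of a holomorphic form is $\gamma_f(s)=\Gamma_{\mathbb R}(s+\mu_f)\Gamma_{\mathbb R}(s+\mu_f+1)$. That of a Maass form is $\prod_\pm\Gamma_{\mathbb R}(s+\frac{1-\kappa_f}2\pm\mu_f)$.

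At $\mu=\frac12$, the gamma factor for odd Maass forms equals the one for weight $2$. In both cases the root number is $-\eta_f$. We therefore split the newforms of level $q$ into the following classes, each with a weight function $\varpi$.

| Class | $\varpi(\mu)$ |
|---|---|
| One fixed weight $k\ge4$ | $1$ |
| Even Maass forms | $(\frac14-\mu^2)(\frac94-\mu^2)e^{\mu^2/2}$ |
| Odd Maass forms and weight $2$ | $(\frac94-\mu^2)e^{\mu^2/2}$ |

Fix a class. On its forms with $L(\frac12,f)\ne0$, the sign $\eta_f$ has a constant value $\eta$. For such a form, $q^{u/2}L(\frac12+u,f)/\gamma_f(\frac12-u)$ is even and entire in $u$. Therefore
$$\frac{L(\frac12,f)}{\gamma_f(\frac12)}=\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}\mathcal V\Big(\frac n{\sqrt q};\mu_f\Big),\qquad \mathcal V(y;\mu_f)=\frac1{\pi i}\int_{(2)}\frac{e^{u^2}y^{-u}}{\gamma_f(\frac12-u)}\frac{du}u .$$

In the last two classes, $\mathcal V(y;\mu)$ is even and entire in $\mu$. For $|\Re\mu|\le2$ it is $O_A(y^{-A}e^{O(|\mu|)})$ for every $A>0$. In the first class it is $O_{A,k}(y^{-A})$.

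By Lemma 9, for each $n\ge1$ there is an admissible $H_n$ of norm $O(q^\varepsilon)$ whose transform is $\varpi(\mu_f)\mathcal V(n/\sqrt q;\mu_f)$ on the class and zero on all other cusp forms. The terms $n>X=q^{1/2+\varepsilon}$ are negligible. Dirichlet inversion gives $\lambda_f(n)=\sum_{d\ell=n}\tau(d)d^{-1/2}\Lambda_f(\ell;\frac12)$. Hence
$$\sum_{f\in\text{class}}\frac{\omega_f\varpi(\mu_f)}{\gamma_f(\frac12)}L(\tfrac12,f)^5=\eta\sum_{d\le X}\frac{\tau(d)}d\sum_{\ell\le X/d}\frac1{\sqrt\ell}\sum_{q_f=q}\omega_f\eta_fL(\tfrac12,f)^4\Lambda_f(\ell;\tfrac12)\widehat{H_{d\ell}}(f)+O(1).$$
By Proposition 5, the right side is $O(q^{1+O(\varepsilon)})$.

Every term on the left is nonnegative. The coefficient of $L(\frac12,f)^5$ is $\gg_k q^{-\varepsilon}$ in weight $k$, including $k=2$. For Maass forms it is $\gg q^{-\varepsilon}e^{-t_f^2}$. This proves both moment bounds, and dropping all but one term gives $L(\frac12,f)\ll q^{1/5+\varepsilon}$. ∎
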